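\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\T}{\mathbb{T}}

\begin{document}

\title[Stable Muskat singularities need a right angle]{On the Muskat problem with viscosity jump: stable singularities need a right angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a large data regularity theorem for the periodic 2D Muskat problem with arbitrary viscosities. Suppose that, at one instant, the normal of the interface oscillates by less than a right angle at scale $r$. Then for a time of order $r^2$ the interface can neither lose smoothness nor touch itself while the Rayleigh--Taylor function is nonnegative. This time does not depend on the curvature, the velocity, the viscosity contrast, or a positive lower bound for the Rayleigh--Taylor function, and the interface need not be a graph. Hence a singularity in the stable regime at time $T$ forces the normal to turn by almost $\pi/2$ within distance $O(\sqrt{T-t})$. The proof rests on a maximum principle for the Lorentzian curvature $f''/(1-f'^2)^{3/2}$. It follows that a stable graph of slope less than one is global unless the Rayleigh--Taylor function vanishes on a smooth interface, and we give an explicit condition that excludes this. Reversing time yields ill-posedness for every non-smooth datum in the unstable regime.
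\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

Two immiscible fluids in a homogeneous porous medium obey Darcy's law and the incompressibility condition
\begin{equation}\label{Darcy}
\mu u=-\nabla p-\rho e_2,\qquad \nabla\cdot u=0 .
\end{equation}
Here $u$ is the velocity, $p$ is the pressure, and permeability and gravity have been set to one. The viscosity and the density take constant values $\mu^j>0$ and $\rho^j$ in the region $D^j(t)$, with $D^1(t)$ on top. The Muskat problem \cite{Mu} is to describe the common boundary $\Gamma(t)$, which is carried by the flow. In the plane it coincides with the two-phase Hele-Shaw problem \cite{ST}. The motion depends on the fluids only through
$$
A_\mu=\frac{\mu^2-\mu^1}{\mu^2+\mu^1},\qquad A_\rho=\frac{\rho^2-\rho^1}{\mu^2+\mu^1}.
$$

Well-posedness is governed by the Rayleigh--Taylor function $\sigma$, a multiple of the jump of the normal derivative of the pressure. When $\sigma>0$, local existence with viscosity jump was proved in \cite{Am,CCG}. It has since been obtained in $H^2$ \cite{Ma}, in all subcritical Sobolev spaces \cite{NP,MP}, and in critical Besov spaces \cite{AMW}. When $\sigma<0$ the problem is ill-posed, and nearly flat interfaces can become singular \cite{SCH}. Stable graphs can overturn \cite{CCFGL} and afterwards lose regularity \cite{CCFG}. An interface in contact with a rigid bottom can also become singular while it is stable \cite{Zl}.

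For $A_\mu=0$ much is known about what prevents singularities. Slopes smaller than one satisfy a maximum principle \cite{CG} and give global weak solutions \cite{CCGS}. Constantin, Gancedo, Shvydkoy and Vicol \cite{CGSV} used pointwise estimates on $f''$ to show that a graph $x_2=f(x_1,t)$ stays regular while its slope is bounded and uniformly continuous. Cameron \cite{Ca} proved global regularity when $\max f_0'\cdot\max(-f_0')<1$.

These arguments use the explicit contour equation available for $A_\mu=0$. With a viscosity jump the velocity is defined by an integral equation, and the slope gives no pointwise control of the velocity or of $\sigma$. Gancedo, Garc\'ia-Ju\'arez, Patel and Strain \cite{GGPS}, whose work is our starting point, emphasized the resulting lack of maximum principles. They obtained global solutions for slopes of medium size in the Wiener algebra, and Nguyen \cite{Ng} treated small data in $\dot B^1_{\infty,1}$. The one-phase problem has a comparison principle and a large data theory \cite{DGN}. For two fluids of different viscosities we know of no published counterpart of \cite{CGSV} or \cite{Ca}.

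This paper gives such a regularity theory, uniformly in $A_\mu$. We show that while $\sigma\ge0$ no singularity can form unless the normal turns by a right angle at arbitrarily small scales. The hypothesis is imposed at a single time and involves only the Lipschitz character of the curve. It allows overhangs and zeros of $\sigma$, so it applies up to the instant at which the stable regime is lost.

The method avoids the integral equation altogether. The pressure is the single layer potential of $\sigma$, as noted in \cite{CCG}. A stable interface therefore moves under the attraction of sinks placed on itself, and their total strength is conserved. We estimate the effect of one sink at a time, so that nothing needs to be known about $\sigma$ except its sign. The key fact is that no sink can increase the maximum of the curvature, provided the curvature is measured in a Lorentzian metric for which the interface is spacelike. Our comparison of a curvature with a two-point curvature is in the spirit of \cite{An}. To localize, we extend the tangent to a vector field on the plane, a device familiar from relative entropy methods such as \cite{FH}.

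We do not prove that the Rayleigh--Taylor sign persists for general data. We also do not decide whether a singularity can form with a bounded slope and an acute corner, and we do not treat the 3D problem.

\section{Formulation of the Problem}\label{formulation}

We identify $\mathbb R^2$ with $\mathbb C$ and write $\T=\mathbb R/2\pi\mathbb Z$. The flow is $2\pi$-periodic in $x_1$, and $u\to0$ as $|x_2|\to\infty$. A \emph{smooth solution} is one whose interface has a parameterization $z(\alpha,t)$ that is smooth, injective in $\alpha$, and satisfies $z_\alpha\neq0$ and $z(\alpha+2\pi,t)=z(\alpha,t)+2\pi$. Let $s$ be arclength, $\tau=e^{i\theta}=z_s$ the tangent, $n=i\tau$ the normal pointing into $D^1$, and $\kappa=\theta_s$ the curvature.

The pressure and the normal velocity $V=u\cdot n$ are continuous across $\Gamma$, and \eqref{Darcy} gives
\begin{equation}\label{twosides}
\mu^jV=-\partial_np^j-\rho^jn_2,\qquad j=1,2 .
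\end{equation}
We normalize the Rayleigh--Taylor function as
\begin{equation}\label{RT}
\sigma=\frac{\partial_np^1-\partial_np^2}{\mu^1+\mu^2}=A_\mu V+A_\rho n_2 .
\end{equation}
Integrals over $\Gamma$ are taken over one period. Since $\int_\Gamma V\,ds=0$,
\begin{equation}\label{mass}
\int_\Gamma\sigma\,ds=2\pi A_\rho .
\end{equation}
The pressure is harmonic in each fluid. Its jump conditions and its behavior at infinity give, up to a constant,
$$
p(x)=-\frac{\rho^1+\rho^2}{2}\,x_2+\frac{\mu^1+\mu^2}{2\pi}\int_\Gamma\log\Big|\sin\frac{x-z(s')}{2}\Big|\,\sigma(s')\,ds'.
$$
Adding the two equations \eqref{twosides}, we obtain the contour equation
\begin{equation}\label{contour}
V(s)=\frac1\pi\int_\Gamma\im\Big[\frac{\tau(s)}2\cot\frac{z(s)-z(s')}2\Big]\sigma(s')\,ds' .
\end{equation}
The kernel is smooth, also on the diagonal. Equations \eqref{RT} and \eqref{contour} determine $\sigma$ from the curve, and $\sigma$ depends continuously on it \cite{CCG,Ma}.

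We parameterize so that $z_t=Vn$. Then
\begin{equation}\label{kinematics}
\theta_t=V_s,\qquad \kappa_t=V_{ss}+\kappa^2V,\qquad [\partial_t,\partial_s]=\kappa V\partial_s .
\end{equation}
If $F$ is a function of $z,\theta,\kappa,\kappa_s,\dots$, we denote by $\dot F[U]$ its rate of change, computed from these rules, under a normal velocity $U$. This is local and linear in $U$, and $F_t=\dot F[V]$.

We use the following standard fact without further mention. The spatial maximum or minimum of a smooth periodic function is locally Lipschitz in time, and its derivative equals, almost everywhere, the time derivative at an extremal point.

\section{Main Results}\label{results}

For $r>0$ let
$$
\Theta(\Gamma,r)=\sup\big\{\angle(n(P),n(Q)):\ P,Q\in\Gamma,\ |P-Q|\le r\big\}\in[0,\pi].
$$
A graph with $|f'|\le L$ has $\Theta(\Gamma,r)\le2\arctan L$ for every $r$.

\begin{thm}[Regularity below a right angle]\label{main}
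For every $0<\Theta<\pi/2$ there are $c,C>0$, depending only on $\Theta$, with the following property. Let $A_\rho>0$, and let $\Gamma(t)$ be a smooth solution on $[0,T)$ with $\sigma\ge0$. Suppose that, for some $0<r\le1$,
$$
\Theta(\Gamma(0),r)\le\Theta\qquad\text{and}\qquad A_\rho T\le c\,r^2 .
$$
Then $\Gamma(t)$ converges in $C^\infty$ to a smooth embedded curve as $t\to T$. Moreover,
\begin{equation}\label{curvaturebound}
\|\kappa(t)\|_{L^\infty}\le\frac Cr+C\Big(\|\kappa(0)\|_{L^\infty}^{-1}+\int_0^t\min\sigma(\cdot,t')\,dt'\Big)^{-1},\qquad 0\le t<T .
\end{equation}
\end{thm}

If $\sigma>0$ on the limit curve, the solution continues past $T$ by \cite[Theorem 1.1]{CCG}. If $\sigma$ has a positive lower bound, \eqref{curvaturebound} is an instant smoothing estimate at the parabolic rate $1/t$.

We prove Theorem \ref{main} in four steps. Section \ref{identities} computes the effect of one sink. Sections \ref{normal}, \ref{curvature} and \ref{higher} control the normal, the curvature and the higher derivatives. Applying the theorem from time $t$, with $r^2=A_\rho(T-t)/c$, gives a necessary condition for blow-up.

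\begin{cor}[Shape of a stable singularity]\label{blowup}
Let $A_\rho>0$. Suppose that a smooth solution on $[0,T)$, $T<\infty$, has $\sigma\ge0$ and does not converge in $C^\infty$ to an embedded curve as $t\to T$. Then for every $\Theta<\pi/2$ there is $C_\Theta$ such that
$$
\Theta\Big(\Gamma(t),\,C_\Theta\sqrt{A_\rho(T-t)}\Big)>\Theta\qquad\text{for all $t$ close to $T$.}
$$
\end{cor}

In particular, a graph whose slope is bounded and equicontinuous along one sequence $t_j\to T$ stays smooth up to time $T$. This extends the criterion of \cite{CGSV} to every viscosity contrast.

We turn to graphs $x_2=f(x_1,t)$, for which we use the following result \cite[Theorem 1.5 and the comments after it]{Ma}. Let $A_\rho>0$, and let $\mathcal O$ be the open set of $f\in H^3(\T)$ with $\sigma>0$. Each $f_0\in\mathcal O$ generates a maximal solution $f\in C([0,T_+);\mathcal O)$, which is real analytic for $t>0$. If $T_+<\infty$ and $f$ is uniformly continuous in $H^3$, then $f(t)$ approaches $\partial\mathcal O$ as $t\to T_+$.

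For an angle $\beta$ with $|\theta-\beta|<\pi/4$, define the \emph{Lorentzian curvature}
\begin{equation}\label{kdef}
k_\beta=\frac{\kappa}{\cos^{3/2}2(\theta-\beta)} .
\end{equation}
On a graph, $k_0=f''/(1-f'^2)^{3/2}$.

\begin{thm}[Maximum principles and dichotomy]\label{graphs}
Let $f_0\in\mathcal O$ satisfy $\max f_0'\cdot\max(-f_0')<1$, and let $\beta$ be the midpoint of the range of $\arctan f_0'$. Then, for every $A_\mu$, the quantities
$$
\max f',\qquad \max(-f'),\qquad \|k_\beta\|_{L^\infty},\qquad e^{A_\rho t/2}\sinh\big(\tfrac12\osc f\big)
$$
are nonincreasing on $[0,T_+)$. Moreover, one of the following holds.
\begin{enumerate}
\item $T_+=\infty$, and $f(t)$ converges exponentially in $C^1$ to a constant.
\item $T_+<\infty$, and $f(t)$ converges in $C^\infty$ to a graph on which $\min\sigma=0$.
\end{enumerate}
\end{thm}

For $A_\mu=0$ the second case is impossible by \eqref{RT}, and we recover the periodic version of the global regularity in \cite{Ca}. The next condition excludes it for general viscosities. We write $\log_+=\max(\log,0)$.

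\begin{thm}[Global existence]\label{global}
Let $A_\rho>0$, and let $f_0\in H^3(\T)$ have $0<L=\|f_0'\|_{L^\infty}<1$. Put $K_0=\|f_0''/(1-f_0'^2)^{3/2}\|_{L^\infty}$. If
\begin{equation}\label{condition}
|A_\mu|\,L\,\Big(3+\log_+\frac{K_0}{L}\Big)\le\frac13 ,
\end{equation}
then $f_0\in\mathcal O$, $T_+=\infty$, and $\sigma\sqrt{1+f'^2}\ge A_\rho/4$ for all time.
\end{thm}

Condition \eqref{condition} places no bound on the Wiener norm of $f_0'$ used in \cite{GGPS}. As $A_\mu\to0$ it admits every datum of slope less than one. Theorems \ref{graphs} and \ref{global} are proved in Section \ref{maximum}.

Our last result, proved in Section \ref{illposed}, says that in the unstable regime any defect of smoothness forces large angles at once.

\begin{thm}[Ill-posedness]\label{ill}
Let $A_\rho<0$, and let $\Gamma(t)$ be a smooth solution on $(0,T)$ with $\sigma\le0$. Suppose that, as $t\to0$, $\Gamma(t)$ converges in the Hausdorff distance to a closed set $\Gamma_0$ that is not a smooth embedded curve. Then for every $\Theta<\pi/2$,
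$$
\Theta\Big(\Gamma(t),\,C_\Theta\sqrt{|A_\rho|t}\Big)>\Theta\qquad\text{for all small }t>0 .
$$
In particular, no such solution consists of graphs with $|f'|\le L<1$.
\end{thm}

\begin{remark}
If $u\to u_\infty e_2$ at infinity, passing to the moving frame replaces $A_\rho$ by $A_\rho+A_\mu u_\infty$. The results therefore cover viscous displacement without gravity as well.
\end{remark}

\section{A Priori Identities for One Sink}\label{identities}

\begin{lemma}\label{holomorphic}
Let $W$ be holomorphic near a point of $\Gamma$, and set
$$
DF=\dot F[\im(\tau W)]-\re(\tau W)F_s .
$$
Then $Dz=-\overline W$, $[D,\partial_s]=\re(\tau^2W')\partial_s$, and
$$
D\theta=\im(\tau^2W'),\qquad D\kappa=3\kappa\re(\tau^2W')+\im(\tau^3W'').
$$
\end{lemma}

\begin{proof}
Insert in \eqref{kinematics} the formulas
$$
(\tau W)_s=i\kappa\tau W+\tau^2W',\qquad
(\tau W)_{ss}=(i\kappa_s-\kappa^2)\tau W+3i\kappa\tau^2W'+\tau^3W''. \qedhere
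$$
\end{proof}

A \emph{sink} at $z(s')$ corresponds to $W=1/(z-z(s'))$. For $s\ne s'$ we write
$$
d=s-s',\qquad z(s)-z(s')=qe^{i\phi}\ \text{ with }\ q/d>0,\qquad \psi=\theta(s)-\phi .
$$
Thus $q$ is the signed length of the chord, and $\tau W=e^{i\psi}/q$. The normal velocity $v=\im(\tau W)$ due to the sink satisfies
\begin{equation}\label{sink}
v=\frac{\sin\psi}{q},\qquad v_s=\frac{2\cos\psi}{q^2}\Big(\frac{\kappa q}2-\sin\psi\Big).
\end{equation}

For $S\neq0$ and $h\in C([0,1])$ define
$$
\mathcal J_S[h]=\frac1S\Big(\frac1{I_-}-\frac1{I_+}\Big),\qquad I_\pm=\int_0^1e^{\pm Sh(x)}\,dx .
$$
This functional is odd in $h$, and direct integration gives $\mathcal J_S[kx]=k$ for every constant $k$. It is increasing in $h$, because its derivative in the direction $g$ is
\begin{equation}\label{Jprime}
\int_0^1\Big(\frac{e^{-Sh}}{I_-^2}+\frac{e^{Sh}}{I_+^2}\Big)g\,dx .
\end{equation}
Consequently,
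\begin{equation}\label{Jcompare}
|h|\le\bar h\quad\Longrightarrow\quad|\mathcal J_S[h]|\le\mathcal J_S[\bar h].
\end{equation}

The next lemma is stated for $\beta=0$. A rotation gives the general case.

\begin{lemma}\label{key}
Suppose that $|\theta|<\pi/4$ on the arc between $s'$ and $s$. With $\theta=\theta(s)$, put
$$
R=\frac{\cos2\phi}{\cos2\theta}>0,\qquad J=\frac{2\sin\psi}{q\cos2\phi\,\sqrt{\cos2\theta}} .
$$
Then, at $s$,
\begin{equation}\label{keyidentity}
\dot k_0[v]=\frac{\cos\psi}{q}\,\partial_sk_0+\frac R{q^2}\Big((3-4\sin^2\psi)J-3k_0\Big).
\end{equation}
Let $S=\int_{s'}^s\sqrt{\cos2\theta}$, and label the point $z(\xi)$ of the arc by $x=S^{-1}\int_\xi^s\sqrt{\cos2\theta}\in[0,1]$. Then
\begin{equation}\label{Jformula}
J=\mathcal J_S[h],\qquad h(x)=\int_0^xk_0\,dx' .
\end{equation}
In particular, $|J|$ is at most the maximum of $|k_0|$ on the arc.
\end{lemma}

\begin{proof}
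Lemma \ref{holomorphic} gives
$$
D\theta=-\frac{\sin2\psi}{q^2},\qquad D\kappa=-\frac{3\kappa\cos2\psi}{q^2}+\frac{2\sin3\psi}{q^3}.
$$
Hence
$$
Dk_0=\frac{2\sin3\psi}{q^3\cos^{3/2}2\theta}-\frac{3k_0}{q^2}\big(\cos2\psi+\tan2\theta\sin2\psi\big).
$$
The last parenthesis equals $R$, and $\sin3\psi=(3-4\sin^2\psi)\sin\psi$. This proves \eqref{keyidentity}.

Next let $\chi=\operatorname{artanh}(\tan\theta)$ along the arc. Then
$$
\cos\theta\pm\sin\theta=\sqrt{\cos2\theta}\,e^{\pm\chi},\qquad \chi_s=k_0\sqrt{\cos2\theta}.
$$
So $\chi=\chi(s)-Sh(x)$. Integrating the first identity from $s'$ to $s$ gives
$$
q(\cos\phi\pm\sin\phi)=Se^{\pm\chi(s)}I_\mp .
$$
Therefore
$$
\mathcal J_S[h]=\frac1{q\sqrt{\cos2\theta}}\Big(\frac{\cos\theta+\sin\theta}{\cos\phi+\sin\phi}-\frac{\cos\theta-\sin\theta}{\cos\phi-\sin\phi}\Big)=J .
$$
The last claim is \eqref{Jcompare} with $\bar h=x\max|k_0|$.
\end{proof}

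Geometrically, $J$ is the Lorentzian curvature of the hyperbola with asymptotic slopes $\pm1$ that is tangent to $\Gamma$ at $z(s)$ and passes through the sink. Since $|3-4\sin^2\psi|\le3$, the right side of \eqref{keyidentity} is nonpositive at a point where $k_0=\max|k_0|$.

\section{A Priori Estimate on the Normal}\label{normal}

In Sections \ref{normal}--\ref{higher} we assume the hypotheses of Theorem \ref{main}. Until Section \ref{higher}, all constants depend only on $\Theta$.

We rescale $z\mapsto z/r$ and $t\mapsto2A_\rho t/r^2$, and keep the same letters. By \eqref{mass} and \eqref{contour},
\begin{equation}\label{scaled}
V(s)=\int_\Gamma\im\big[\tau(s)H(z(s)-z(s'))\big]\,dm(s'),\qquad H(\zeta)=\frac r2\cot\frac{r\zeta}2 ,
\end{equation}
where $m$ is a probability measure on a period. It satisfies $dm\ge m_0(t)\,ds$ with $m_0=r\min\sigma/(2\pi A_\rho)\ge0$. We use nothing else about $m$. The period is now $2\pi/r$, we have $\Theta(\Gamma(0),1)\le\Theta$, and we may assume that $T$ is small in terms of $\Theta$.

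Take a periodic partition of unity $\{\varphi_j\}$ on the plane, with supports of diameter at most one, bounded overlap and uniformly bounded $C^2$ norms. The tangents of $\Gamma(0)$ in the support of $\varphi_j$ make an angle at most $\Theta/2$ with some unit vector $b_j$, which we choose periodically. The time independent field $b=\sum\varphi_jb_j$ satisfies
$$
|b|\le1,\qquad\|b\|_{C^2}\le C,\qquad b\cdot\tau\ge\cos\frac\Theta2=:\frac1{\sqrt2}+3\delta\quad\text{on }\Gamma(0),
$$
with $\delta>0$. We shall propagate the inequality
\begin{equation}\label{bootstrap}
\lambda(t):=\min_{\Gamma(t)}b\cdot\tau\ge\frac1{\sqrt2}+2\delta .
\end{equation}
Fix $d_0=d_0(\Theta)\le1$ with $d_0\|\nabla b\|_{L^\infty}\le\delta$. The \emph{near arc} of $P=z(s)$ is $\{z(s'):|s-s'|\le d_0\}$, and a sink on it is called a near sink.

\begin{lemma}\label{splitting}
Assume \eqref{bootstrap} at some time, and let $P\in\Gamma$.
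\begin{enumerate}
\item The tangents and chords of the near arc make an angle at most $\pi/4-c$ with $b(P)$. For a near sink, $|\psi|\le\pi/2-c$ and $1/\sqrt2\le q/d\le1$.
\item Every point of $\Gamma$ within distance $d_0/2$ of $P$ lies on the near arc.
\item In a neighborhood of $P$,
\begin{equation}\label{split}
V=\int_{\mathrm{near\ arc}}v\,dm+\im(\tau W),
\end{equation}
where $W$ is holomorphic and $|W^{(j)}(P)|\le C_j$ for all $j\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
At every point of $\Gamma$ in the closed disc $\mathcal B$ of center $P$ and radius $d_0$ we have $b(P)\cdot\tau\ge1/\sqrt2+\delta$. This gives (1).

Consider a chord of $\mathcal B$ oriented along $ib(P)$. At each intersection with $\Gamma$ it passes transversally from $D^2$ to $D^1$, so there is at most one intersection. The near arc lies in $\mathcal B$ and meets every such chord at distance at most $d_0/\sqrt2$ from $P$. This gives (2).

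For (3), integrate in \eqref{scaled} over the period centered at $P$, and subtract $1/\zeta$ from $H$ for near sinks. Uniformly in $r\le1$, we have $|H(\zeta)-1/\zeta|\le C$ for $|\zeta|\le\pi$, and
$$
|H(\zeta)|\le C+\frac{C}{\operatorname{dist}(\zeta,2\pi r^{-1}\mathbb Z)} .
$$
By (2), the remaining field $W$ is holomorphic and bounded on the disc of radius $d_0/4$ about $P$. Cauchy's estimates finish the proof.
\end{proof}

We call $\im(\tau W)$ the far field. At a critical point of a quantity $F$, its contribution to $F_t$ is $DF$, as given by Lemma \ref{holomorphic}.

\begin{prop}\label{angle}
If $T$ is small enough in terms of $\Theta$, then \eqref{bootstrap} holds on $[0,T)$.
\end{prop}

\begin{proof}
It suffices to show that $\lambda'\ge-C$ as long as \eqref{bootstrap} holds. Let the minimum be attained at $P=z(s)$, and put $B=\nabla b(P)$ and $\nu=b(P)\cdot n$. At $P$,
\begin{equation}\label{critical}
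B\tau\cdot\tau=-\kappa\nu,\qquad (b\cdot\tau)_t=\nu V_s+V\,Bn\cdot\tau .
\end{equation}
The far field contributes $O(1)$, because $Dz$ and $D\theta$ are bounded.

Consider a near sink. Let $e=e^{i\phi}$, and let $\langle\cdot\rangle$ denote the mean over the arc between $s'$ and $s$. We have $\langle\tau\rangle=(q/d)e$, so
$$
\varepsilon^2:=\langle|\tau-e|^2\rangle=2(1-q/d).
$$
On this arc $z(\xi)-P=(\xi-s)e+O(|d|\varepsilon)$. Taylor's formula for $b$ gives
\begin{align*}
\lambda\le\langle b\cdot\tau\rangle
&=\Big(1-\frac{\varepsilon^2}2\Big)b(P)\cdot e-\frac q2\,Be\cdot e+O(|d|\varepsilon+d^2)\\
&\le b(P)\cdot e-\frac q2\,Be\cdot e+Cd^2 .
\end{align*}
In the last step we used $b(P)\cdot e\ge1/\sqrt2$ to absorb the term $|d|\varepsilon$.

Now $b(P)\cdot e=\lambda\cos\psi-\nu\sin\psi$, and $Be\cdot e=-\kappa\nu+O(|\psi|)$ by \eqref{critical}. Hence
$$
\nu\Big(\frac{\kappa q}2-\sin\psi\Big)\ge\lambda(1-\cos\psi)-C|\psi||d|-Cd^2\ge c\psi^2-Cd^2 .
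$$
Since $\cos\psi\ge c$, formula \eqref{sink} yields
$$
\nu v_s+v\,Bn\cdot\tau\ge c\,\frac{\psi^2}{d^2}-C\,\frac{|\psi|}{|d|}-C\ge-C .
$$
Integrating against the probability measure $m$ gives $\lambda'\ge-C$.
\end{proof}

\section{The Curvature Estimate}\label{curvature}

Let $\beta(z)=\arg b(z)$. By \eqref{bootstrap}, its first two derivatives are bounded within distance $d_0$ of $\Gamma(t)$, and $|\theta-\beta|\le\pi/4-c$ on $\Gamma(t)$. We set
$$
k=\frac{\kappa}{\cos^{3/2}2(\theta-\beta(z))},\qquad K(t)=\max_{\Gamma(t)}|k| ,
$$
so that $|\kappa|\le|k|\le C|\kappa|$.

\begin{prop}\label{Kprop}
At almost every time at which $K\ge1/d_0$,
\begin{equation}\label{Kode}
K'\le CK-c\,m_0K^2 .
\end{equation}
\end{prop}

\begin{proof}
Let the maximum of $|k|$ be attained at $P=z(s)$. The decomposition \eqref{split} keeps its form under rotations and reflections, so we may assume $k(P)=K$ and $\beta(P)=0$. By Lemma \ref{holomorphic}, the far field contributes $O(K)$ to $k_t(P)$. We claim that every near sink satisfies
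\begin{equation}\label{claim}
\frac{\dot k[v]}K\le C-c\min(K^2,d^{-2}).
\end{equation}
This implies \eqref{Kode}, because $m$ has mass one and $\int_{|d|\le d_0}\min(K^2,d^{-2})\,dm\ge2m_0K$.

We first compare $k$ with the curvature $k_0$ of the frozen angle. On the near arc,
\begin{equation}\label{freeze}
k_0=k\,\big(1+3\beta(z)\tan2\theta+O(\beta(z)^2)\big).
\end{equation}
Since $k_s(P)=0$, we get $\partial_sk_0(P)=aK$, where $a=3\tan2\theta\,(\tau\cdot\nabla\beta)(P)$ is bounded. Likewise $\dot k[v]=\dot k_0[v]+O(K|v|)$ at $P$. With $j=J/K$, identity \eqref{keyidentity} becomes
\begin{equation}\label{local}
\frac{\dot k[v]}K=\frac{a\cos\psi}q+O\Big(\frac{|\psi|}{|d|}\Big)+\frac R{q^2}\Big((3-4\sin^2\psi)j-3\Big),
\end{equation}
where $c\le R\le C$.

\smallskip
\emph{A bound for $j$.} From its definition, $|J|\le C/|d|$. So there is $C_0$ such that $|j|\le1/2$ when $K|d|>C_0$.

Suppose that $K|d|\le C_0$. Between $s'$ and $s$ the angle $\theta$ varies by at most $K|d|$. In the notation of Lemma \ref{key}, and since $K\ge1$, it follows that
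$$
\xi-s=-dx+O(Kd^2),\qquad 3\beta(z(\xi))\tan2\theta(\xi)=a(\xi-s)+O(Kd^2).
$$
Then \eqref{freeze} and $|k|\le K$ give $|k_0|\le K(1-adx+CKd^2)$ on the arc. Hence
$$
|h(x)|\le\bar h(x):=K\Big(x-\frac{ad}2x^2+CKd^2x\Big).
$$
For every function on the segment joining $Kx$ to $\bar h$, the exponents in \eqref{Jprime} are $O(K|d|)$, so the weight there is $2+O(K|d|)$. Using \eqref{Jcompare}, \eqref{Jformula} and $\mathcal J_S[Kx]=K$, we obtain
\begin{equation}\label{jbound}
|j|\le1-\frac{ad}3+CKd^2 .
\end{equation}
In particular, $|j|\le1+C|d|$ for all near sinks.

\smallskip
\emph{The case $j\le1/2$.} Since $-1\le3-4\sin^2\psi\le3$, we have
$$
(3-4\sin^2\psi)j\le\max(3/2,|j|)\le3/2+C|d| .
$$
So \eqref{local} is at most $C/|d|-c/d^2$, which gives \eqref{claim}.

\smallskip
\emph{The case $j>1/2$.} Here $K|d|\le C_0$, and the definition of $J$ gives $|\sin\psi|\ge cK|d|$. By \eqref{jbound},
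$$
(3-4\sin^2\psi)j-3\le-ad+CKd^2-cK^2d^2 .
$$
Moreover $|\psi|\le K|d|$, and each of $R$, $\cos\psi$ and $q/d$ equals $1+O(K|d|)$. The two singular terms containing $a$ therefore cancel to leading order:
$$
\frac{a\cos\psi}q-\frac{Rad}{q^2}=O(K).
$$
So \eqref{local} is at most $CK-cK^2$, which again gives \eqref{claim}.
\end{proof}

We can now deduce \eqref{curvaturebound}. While $K\ge1/d_0$, the function $1/K$ satisfies $(1/K)'\ge-C/K+cm_0$. Integrate this from time $0$, or from the last time at which $K=1/d_0$ if there is one. The result is
$$
K(t)\le C+C\Big(K(0)^{-1}+\int_0^tm_0\Big)^{-1}.
$$
In the original variables $\int_0^tm_0$ equals $(\pi r)^{-1}\int_0^t\min\sigma$, so undoing the scaling gives \eqref{curvaturebound}.

\section{Higher Derivatives}\label{higher}

Since $\sigma$ may vanish, parabolic regularity is not available. We argue once more with one sink at a time. Constants may now depend on the initial curve and on the order of differentiation, but not on $t<T$.

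\begin{prop}\label{higherprop}
For every $N\ge0$, $\kappa^{(N)}=\partial_s^N\kappa$ is bounded uniformly on $[0,T)$.
\end{prop}

\begin{proof}
The case $N=0$ was just proved. Let $N\ge1$, assume the result for lower orders, and put $M=1+\|\kappa^{(N)}\|_{L^\infty}$. It suffices to show that $M'\le CM$.

Let $P=z(s)$ be a maximum point of $\kappa^{(N)}$, so that $\kappa^{(N+1)}(P)=0$. A minimum point is treated in the same way. By Lemma \ref{holomorphic}, the far field contributes
$$
\partial_s^N(D\kappa)+\sum_{l=1}^N\partial_s^{N-l}\big(\re(\tau^2W')\kappa^{(l)}\big)=O(M)
$$
to $\partial_t\kappa^{(N)}(P)$. By \eqref{kinematics}, a near sink contributes
\begin{equation}\label{highsink}
v^{(N+2)}+\sum_{l=0}^N\partial_s^{N-l}\big(\kappa\,v\,\kappa^{(l)}\big).
\end{equation}
We show that this is at most $CM$.

\smallskip
\emph{A formula for $v$.} Regard functions on the arc from the sink to $P$ as functions of $y=\xi-s'$, which runs from $0$ to $d$. Call a function \emph{tame} if its derivatives of order less than $N$ are $O(1)$ and its $N$-th derivative is $O(M)$. Sums and products of tame functions are tame. So are their averages
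$$
\mathcal A_lg(y)=\int_0^1x^lg(xy)\,dx .
$$
Note that $\mathcal A_lg$ is the only bounded solution $F$ of $yF'+(l+1)F=g$.

We have $z-z(s')=yZ$ with $Z=\mathcal A_0\tau$, and $|Z|\ge1/\sqrt2$ by Lemma \ref{splitting}. Thus
$$
w:=\frac{\tau}{z-z(s')}=\frac1y+X+iv,\qquad X+iv=\frac{Z'}Z=\frac{\mathcal A_1(i\kappa\tau)}{Z}.
$$
Hence $X$ and $v$ are tame, and the sum in \eqref{highsink} is $O(M)$. The real and imaginary parts of $w'=i\kappa w-w^2$ are
$$
yX'+2X=yG,\qquad yv'+2v=\kappa+yX(\kappa-2v),
$$
where $G=v^2-\kappa v-X^2$ is tame. Therefore $X=yU$ with $U=\mathcal A_2G$ tame, and
\begin{equation}\label{vformula}
v=\mathcal A_1(\kappa+y^2E),\qquad E=U(\kappa-2v)\ \text{ tame}.
\end{equation}

\smallskip
\emph{One more derivative of $E$.} We claim that
\begin{equation}\label{Eextra}
d\,E^{(N+1)}(d)=O(M).
\end{equation}
The equation $yU'+3U=G$ shows that $yU^{(l)}$ is $O(1)$ for $1\le l\le N$ and $O(M)$ for $l=N+1$. This controls every term in the Leibniz expansion of $E^{(N+1)}$ in which $U$ is differentiated. The remaining term is $U(\kappa^{(N+1)}-2v^{(N+1)})$. Here $\kappa^{(N+1)}(d)=0$, and $yv^{(N+1)}=O(M)$ by \eqref{vformula}. This proves \eqref{Eextra}.

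\smallskip
\emph{The leading term.} For a function $g$ let
$$
\mathcal Rg(x)=g(xd)-g(d)-(x-1)d\,g'(d),\qquad 0\le x\le1 .
$$
Take $g=(\kappa+y^2E)^{(N)}$. Differentiating \eqref{vformula} and integrating by parts twice, we find
$$
v^{(N+2)}(d)=\int_0^1x^{N+3}g''(xd)\,dx=\frac{(N+3)(N+2)}{d^2}\int_0^1x^{N+1}\mathcal Rg(x)\,dx .
$$
Now
$$
g=\kappa^{(N)}+y^2E^{(N)}+2NyE^{(N-1)}+N(N-1)E^{(N-2)},
$$
where the last term is absent if $N=1$. We treat the four terms in order.

We have $\mathcal R\kappa^{(N)}\le0$, because $P$ is a maximum point. For the second term, $\mathcal R$ is $O(Md^2)$ by tameness and \eqref{Eextra}. The derivatives of the third and fourth terms oscillate by $O(M|d|)$ on the arc, so for them too $\mathcal R$ is $O(Md^2)$.

Hence $v^{(N+2)}(d)\le CM$. Integrating \eqref{highsink} against $m$ gives $M'\le CM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The bound \eqref{curvaturebound} was obtained in Section \ref{curvature}. By Proposition \ref{higherprop}, the formula $v=\im(Z'/Z)$ and \eqref{split}, every arclength derivative of $V$ is bounded on $[0,T)$.

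Since $\partial_t\log|z_\alpha|=-\kappa V$, the speed $|z_\alpha|$ stays bounded above and below. Differentiating this equation in $\alpha$ and applying Gronwall's inequality inductively bounds all its derivatives. Thus every $\partial_\alpha^lz_t$ is bounded, and $z(\cdot,t)$ converges in $C^\infty$.

Finally, Lemma \ref{splitting} gives $|z(s)-z(s')|\ge\frac12\min(|s-s'|,d_0)$ in the rescaled variables for all $t<T$. So the limit is embedded.
\end{proof}

\section{Maximum Principles and Global Existence}\label{maximum}

We return to the original variables.

\begin{proof}[Proof of Theorem \ref{graphs}]
The solution is smooth for $t>0$ and continuous in $C^2$ at $t=0$, so it is enough to argue for $t>0$. Since
$$
\frac12\cot\frac\zeta2=\lim_{N\to\infty}\sum_{|l|\le N}\frac1{\zeta-2\pi l}
$$
locally uniformly away from the poles, \eqref{contour} writes $V$ as a positive superposition of sinks on the whole curve.

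The hypothesis says that $\osc\theta<\pi/2$ initially. While this holds, at a maximum point of $\theta$ we have $\kappa=0$ and $0\le\psi<\pi/2$ for every sink. Then $v_s\le0$ by \eqref{sink}, so $\max\theta$ does not increase. In the same way $\min\theta$ does not decrease. Hence $|\theta-\beta|\le\frac12\osc\theta(\cdot,0)<\pi/4$ on $[0,T_+)$.

Lemma \ref{key} now applies to every sink. At a point where $|k_\beta|$ is maximal we have $\partial_sk_\beta=0$ and $|J|\le|k_\beta|$. So \eqref{keyidentity} gives $k_\beta\dot k_\beta[v]\le0$, and $\|k_\beta\|_{L^\infty}$ does not increase.

For the amplitude, note that $\tau=1$ at the extrema of $f$, and that for $h\ge0$
$$
\im\frac12\cot\frac{x+ih}2=-\frac12\,\frac{\sinh h}{\cosh h-\cos x}\le-\frac12\tanh\frac h2 .
$$
Apply this at a maximum of $f$, and its reflection at a minimum. The subadditivity of $\tanh$ on $[0,\infty)$ and \eqref{mass} give
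$$
\frac d{dt}\osc f\le-\frac1{2\pi}\int_\Gamma\Big(\tanh\frac{\max f-f}2+\tanh\frac{f-\min f}2\Big)\sigma\,ds\le-A_\rho\tanh\frac{\osc f}2 .
$$
This is the fourth monotonicity statement.

If $T_+=\infty$, exponential convergence in $C^1$ follows from the conservation of $\int f$, the bound on $f''$, and the inequality $\|f'\|_{L^\infty}^2\le\|f''\|_{L^\infty}\osc f$.

If $T_+<\infty$, apply Theorem \ref{main} with $r=1$, starting from a time close to $T_+$. The slope is bounded, so $f(t)$ converges in $C^\infty$ to a graph. In particular $f$ is uniformly continuous in $H^3$. The limit therefore lies in $\partial\mathcal O$, which means that $\min\sigma=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
We claim that every graph with $|f'|\le L$ and $|f''|\le K_0$ has
$$
\tilde\sigma:=\sigma\sqrt{1+f'^2}\ge A_\rho/4 .
$$
This suffices. Indeed, it shows that $f_0\in\mathcal O$. The preceding proof applies equally with $\beta=0$, and gives $|f'|\le L$ and $|f''|\le|k_0|\le K_0$ on $[0,T_+)$. So the second case of Theorem \ref{graphs} cannot occur.

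By \eqref{RT} and \eqref{contour}, $\tilde\sigma=A_\rho+A_\mu\mathcal K\tilde\sigma$, where
$$
\mathcal Kg(x)=\frac1\pi\int_{-\pi}^\pi\im\Big[\frac{1+if'(x)}2\cot\frac{y(1+i\Delta)}2\Big]g(x-y)\,dy
$$
and $\Delta=(f(x)-f(x-y))/y$. We estimate $\mathcal K$ on $L^\infty$ using the expansion
$$
\frac12\cot\frac\zeta2=\frac1\zeta-\sum_{l\ge1}c_l\zeta^{2l-1},\qquad c_l>0,\quad|\zeta|<2\pi .
$$
The term $1/\zeta$ gives the kernel $(f'-\Delta)/(y(1+\Delta^2))$, which is bounded in modulus by $\min(K_0/2,2L/|y|)$. Its contribution to the operator norm is at most $\frac{4L}\pi(1+\log_+(K_0/L))$.

For the series we use $|\im[(1+if')(1+i\Delta)^{2l-1}]|\le2^l\cdot2lL$. Its contribution is at most
$$
\frac{2L}\pi\sum_{l\ge1}c_l(\sqrt2\pi)^{2l}=\frac{2L}\pi\Big(1-\frac\pi{\sqrt2}\cot\frac\pi{\sqrt2}\Big)\le\frac{6L}\pi .
$$
Condition \eqref{condition} now gives $\|A_\mu\mathcal K\|\le4/(3\pi)<3/7$. The Neumann series yields $\|\tilde\sigma-A_\rho\|_{L^\infty}\le\frac34A_\rho$, which proves the claim.
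\end{proof}

\section{Ill-posedness}\label{illposed}

\begin{proof}[Proof of Theorem \ref{ill}]
Equations \eqref{RT} and \eqref{contour} are unchanged when $V$, $\sigma$ and $A_\rho$ all change sign. So for $0<t<T$, the family $t'\mapsto\Gamma(t-t')$ is a smooth solution on $[0,t)$ with parameters $A_\mu$ and $|A_\rho|$, and its Rayleigh--Taylor function is nonnegative.

Let $c$ be the constant of Theorem \ref{main}, and let $t$ be so small that $r=\sqrt{|A_\rho|t/c}\le1$. If $\Theta(\Gamma(t),r)\le\Theta$, the reversed solution converges to a smooth embedded curve as $t'\to t$. That curve is $\Gamma_0$, contrary to the hypothesis.
\end{proof}

\end{document}
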